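\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\begin{document}

\title{Length spectral rigidity for billiards\\ in solids of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that every smooth convex solid of revolution in $\R^d$, $d\ge3$, with positive curvature is length spectrally rigid among solids of revolution. No closeness or genericity hypothesis is needed. In $\R^3$, we also show that every solid of revolution close to a non-spherical spheroid is rigid among all smooth convex bodies with positive curvature, with no symmetry required of the deformation. The proofs carry to higher dimension the planar scheme of De Simoi, Kaloshin and Wei \cite{DKW}, in the direct form given to it by Baracco, Bernardi and Nardi \cite{BBN}.
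\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$ be a convex body with smooth boundary and positive principal curvatures. Its length spectrum $\mathcal L(\Omega)$ is the set of lengths of closed billiard trajectories, multiple traversals included. It is tied to the spectrum of the Laplacian by the Poisson relation \cite{PS}. The dynamical version of a conjecture of P. Sarnak \cite{Sar} predicts that rigid motions are the only deformations of $\Omega$ which preserve $\mathcal L(\Omega)$.

In the plane, J. De Simoi, V. Kaloshin and Q. Wei \cite{DKW} proved this for axially symmetric domains close to a circle. They select symmetric periodic orbits accumulating on the boundary. Isospectrality forces a weighted sum of the deformation function to vanish along each of them, and in Lazutkin coordinates these sums control its Fourier coefficients. L. Baracco, O. Bernardi and A. Nardi \cite{BBN} treated symplectic billiards, closing the argument by direct inequalities in a weighted norm; see also \cite{FSV}. C. Fierobe, V. Kaloshin and A. Sorrentino \cite{FKS} treated domains with two axes close to an ellipse. These results share two restrictions: the table is close to an integrable one, and the whole deformation is symmetric. The second restriction has been removed when the initial table is itself an ellipse, of small eccentricity \cite{HZ22} or of almost any eccentricity \cite{Kov}.

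The literature in higher dimension is smaller. G. Popov and P. Topalov \cite{PT} obtained rigidity results for Liouville tables, ellipsoids among them, under symmetry hypotheses. H. Hezari and S. Zelditch \cite{HZ10} studied the Laplace spectrum of analytic domains with $d$ mirror symmetries, and M. de Hoop, J. Ilmavirta and V. Katsnelson \cite{HIK} studied radial metrics on a ball. For solids of revolution, the planar proofs can be run in a meridian section, but both restrictions then remain. For geodesic flows on spheres of revolution, length spectral rigidity is false, as Zoll surfaces show; see \cite{AM}.

Here we remove the first restriction for solids of revolution and, near spheroids, we remove the second.

\medskip
\noindent\textbf{DEFINITION.} Let $\mathcal D$ be the set of convex bodies in $\R^d$ with $C^\infty$ boundary and positive principal curvatures. We identify a body with its support function $h\in C^\infty(S^{d-1})$. Let $\mathcal R\subset\mathcal D$ consist of the bodies invariant under all rotations about the last coordinate axis. A family $(\Omega_\tau)_{|\tau|\le1}\subset\mathcal D$ is a $C^1$ map $\tau\mapsto h_\tau\in C^\infty(S^{d-1})$. It is called
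\begin{itemize}
\item length-isospectral if $\mathcal L(\Omega_\tau)$ does not depend on $\tau$;
\item isometric if every $\Omega_\tau$ is congruent to $\Omega_0$.
\end{itemize}

\noindent\textbf{THEOREM A.} Let $d\ge3$. Every length-isospectral family contained in $\mathcal R$ is isometric.

\medskip
\noindent\textbf{THEOREM B.} Let $d=3$ and let $E\in\mathcal R$ be an ellipsoid which is not a ball. There are $r\in\mathbb N$ and $\delta>0$ with the following property. If $\Omega_0\in\mathcal R$ and $\|h_0-h_E\|_{C^r}<\delta$, then every length-isospectral family $(\Omega_\tau)_{|\tau|\le1}\subset\mathcal D$ through $\Omega_0$ is isometric.

\medskip
To our knowledge, neither statement has appeared before. They concern the length spectrum only, and Theorem B does not cover a full neighborhood of the ball.

Theorem A rests, like \cite{DKW,BBN}, on symmetric orbits through a marked point and on a contraction in a weighted norm. Our marked point runs over a whole meridian, and the orbits close only up to a rotation. As in \cite{HIK}, we obtain information on all of them from those which really close. The result is a functional equation for the deformation, which we solve from the equator towards the poles.

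For Theorem B we show that an isospectral deformation cannot break the rotational symmetry. In the plane, the selected orbits of period $q$ see only one real component of the $q$-th Fourier coefficient, and this is why the deformation must be symmetric. In a solid of revolution, periodic orbits come in circles. Isospectrality keeps enough of these orbits alive to reach every phase, so we see whole Fourier coefficients. The frequency cut-off and interpolation that we use come from \cite{ADK}, and the last step relies on a theorem of Kaloshin and Sorrentino \cite{KS}.

Section \ref{S2} introduces the billiard map and the symmetric orbits. Section \ref{S3} normalizes the families and derives the linear equations. Section \ref{S4} collects facts on spheroids and on nearly glancing orbits. Sections \ref{S5} and \ref{S6} contain the two proofs.

\section{Preliminaries and symmetric orbits}\label{S2}

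In a solid of revolution, each trajectory stays in a three-dimensional subspace containing the axis. The solid therefore has the same length spectrum as its section by such a subspace, and from now on $d=3$. We write $(x,y,z)$ for the coordinates and $\rho=\sqrt{x^2+y^2}$.

\begin{lemma}\label{sard}
For $\Omega\in\mathcal D$, every continuous function from an interval to $\mathcal L(\Omega)$ is constant.
\end{lemma}

\begin{proof}
The lengths of $q$-periodic orbits are critical values of the perimeter, a smooth function on an open subset of $(\partial\Omega)^q$. By Sard's theorem, $\mathcal L(\Omega)$ has measure zero.
\end{proof}

The point of $\partial\Omega$ with outer normal $\nu$ is $p(\nu)=h(\nu)\nu+\nabla h(\nu)$. Thus the set $\Sigma$ of orthonormal pairs $G=(\nu,v)$ is identified with the unit tangent bundle of $\partial\Omega$, whatever $\Omega$ is. Let $X$ be the geodesic vector field and $\kappa(G)$ the normal curvature in the direction $v$.

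To $(G,\phi)$ we associate the line through $p(\nu)$ with direction $u=v\cos\phi-\nu\sin\phi$. At its other intersection $p(\nu')$ with $\partial\Omega$ we write $u=v'\cos\phi'+\nu'\sin\phi'$. The billiard map is $T(G,\phi)=(G',\phi')$; we use it only away from orthogonal reflections. The form $\alpha=\cos\phi\,\langle v,dp\rangle$ satisfies
\begin{equation}\label{exact}
T^*\alpha-\alpha=d\,|p(\nu')-p(\nu)|\qquad(\phi>0),
\end{equation}
and $d\alpha\wedge d\alpha$ is $\sin\phi\cos\phi$ times a volume form, since $\langle v,dp\rangle$ is a contact form. We put $\mathbf J=p\times u$ and $J=\langle\mathbf J,e_3\rangle$. For $\Omega\in\mathcal R$, the function $J$ is preserved by $T$ and generates the rotations about the axis.

\begin{lemma}\label{glancing}
The map $T$ extends smoothly across $\phi=0$, it satisfies $T(G',-\phi')=(G,-\phi)$, and
\[
G'=G+\frac{2\phi}{\kappa}X+O(\phi^2),\qquad \kappa(G')^{-1/3}\phi'=\kappa(G)^{-1/3}\phi+O(\phi^3).
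\]
It depends smoothly on $h$, with a finite loss of derivatives.
\end{lemma}

\begin{proof}
Write $\partial\Omega$ as the graph of a convex function $f$ over the tangent plane at $p(\nu)$. Then $f(sv)=\frac12\kappa s^2+\frac16(X\kappa)s^3+O(s^4)$, and the second intersection is given by $f(sv)/s=\tan\phi$. The implicit function theorem gives the smoothness statements and $s=2\phi/\kappa+O(\phi^2)$. The vector $v'$ is the normalized tangential projection of $u$, so to first order it is the parallel transport of $v$. Finally,
\[
\sin\phi'=\big(\partial_sf(sv)-f(sv)/s\big)(1+O(s^2))=\tfrac12\kappa s+\tfrac13(X\kappa)s^2+O(s^3),
\]
whence $\phi'/\phi=1+\frac13sX\kappa/\kappa+O(s^2)$. The identity $T(G',-\phi')=(G,-\phi)$ follows from the definition.
\end{proof}

We call $\Omega\in\mathcal R$ \emph{centered} if its equator, the parallel of largest radius, lies in $z=0$. Let $\mathcal C=\partial\Omega\cap\{y=0\}$. Given a marked point $p_0\in\mathcal C$, an odd number $q=2k+1$ and $\sigma>0$, consider the orbit leaving $p_0$ with
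\[
v=e_2,\qquad \phi=\sigma\kappa^{1/3}/q.
\]
Denote its vertices, heights, normals, angles and outgoing directions by $p_j,z_j,\nu_j,\phi_j,u_j$.

\begin{lemma}\label{symmetric}
Let $(\Omega_\tau)\subset\mathcal R$ be a centered family. For all large odd $q$ there is a function $\sigma=\sigma_q(p_0,\tau)$ for which the chord $p_kp_{k+1}$ is horizontal. It is smooth in $p_0$ and, with all its $p_0$-derivatives, $C^1$ in $\tau$. As $q\to\infty$, it converges in $C^\infty(\mathcal C)$ to a positive function. The polygon $p_0\dots p_k$ converges to half an oscillation of the geodesic issued from $(p_0,e_2)$. Moreover
\[
z_{q-j}=z_j,\qquad p_{j+q}=R_\Delta p_j,
\]
where $R_\Delta$ is the rotation about the axis by an angle $\Delta(p_0,\tau)$. If $p_0$ is a pole, then $\Delta\in2\pi\Z$.
\end{lemma}

\begin{proof}
By Lemma \ref{glancing}, in the variables $(G,\sigma)$ we have
\[
T=\mathrm{id}+q^{-1}(2\sigma\kappa^{-2/3}X,0)+O(q^{-2})
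\]
with all derivatives. This is an Euler scheme, so $T^k$ converges in $C^\infty$ to the map which fixes $\sigma$ and moves $G$ for time $\sigma$ along $\kappa^{-2/3}X$.

Along a geodesic, $\ddot z=-\kappa\langle\nu,e_3\rangle=-cz$ with $c$ smooth and positive. Hence $\zeta=z/z_0$ solves $\ddot\zeta=-c\zeta$, $\zeta(0)=1$, $\dot\zeta(0)=0$, and this defines $\zeta$ also when $z_0=0$. The first positive zero of $\dot\zeta$, which ends the half oscillation, is simple and depends smoothly on $p_0$. The function $\langle u_k,e_3\rangle/z_0$ is smooth, because the equatorial plane is invariant, and it converges in $C^\infty$ to $\dot\zeta$. The implicit function theorem yields $\sigma_q$, uniformly in $(p_0,\tau)$.

Let $S_0$ be the reflection in $y=0$ and $S_1$ the reflection exchanging $p_k$ and $p_{k+1}$. Both mirrors contain the axis. We have $p_{-j}=S_0p_j$ and $p_{q-j}=S_1p_j$, so $R_\Delta=S_1S_0$. If $p_0$ is a pole, the orbit lies in $x=0$ and $S_1=S_0$.
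\end{proof}

\section{Normalizations and deformation functions}\label{S3}

We use two normalizations, both made by rigid motions of class $C^1$ in $\tau$.
\begin{itemize}
\item[$(a)$] A family in $\mathcal R$ is centered by translations along the axis.
\item[$(b)$] The width $h_E(\nu)+h_E(-\nu)$ has a nondegenerate critical point at $e_3$. Hence every body near $E$ has a double normal close to the axis, depending smoothly on the body. We move it onto the axis, so that $\nabla h(\pm e_3)=0$, and call the body \emph{aligned}. Bodies in $\mathcal R$ are not moved.
\end{itemize}
Let $Z$ be the vector field $e_3\times\nu$ on $S^2$. The deformation function is $\partial_\tau h_\tau$ in the first theorem below and $Zh_\tau$ in the second.

\begin{theorem}\label{TA}
For a centered length-isospectral family in $\mathcal R$, we have $\partial_\tau h_\tau\equiv0$.
\end{theorem}

\begin{theorem}\label{TB}
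There is a $C^\infty$ neighborhood $\mathcal U$ of $h_E$ with the following property. If $(\Omega_\tau)_{0\le\tau\le1}$ is a continuous, aligned, length-isospectral path in $\mathcal U$ and $\Omega_0\in\mathcal R$, then $Zh_\tau\equiv0$.
\end{theorem}

Theorem \ref{TA} is Theorem A. To deduce Theorem B, choose $r,\delta$ so that the corresponding ball lies in $\mathcal U$. For small $|\tau|$ the aligned family lies in $\mathcal R$ by Theorem \ref{TB}, so it is isometric by Theorem A. The same argument shows that the set of $\tau$ for which $\Omega_\tau$ is congruent to $\Omega_0$ is open. Since this set is also closed, it is $[-1,1]$.

\begin{proposition}\label{linear}
In the setting of Theorem \ref{TA}, put $n=\partial_\tau h_\tau$. For all large odd $q$, every orbit of Lemma \ref{symmetric} satisfies
\begin{equation}\label{M}
M:=\sum_{j=0}^{q-1}2\sin\phi_j\,n(\nu_j)=0.
\end{equation}
\end{proposition}

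\begin{proof}
Let $L$ be the length of $p_0\dots p_q$. We have $u_{j-1}-u_j=2\sin\phi_j\,\nu_j$, $\langle\nu_j,dp_j\rangle=n(\nu_j)\,d\tau$ and $p_q=R_\Delta p_0$. The first variation of length is therefore
\[
dL=M\,d\tau+J\,d\Delta.
\]
The function $J=x\cos\phi$ on $\mathcal C$ is $C^2$-close to $x$. So it has exactly two critical points, and it is a coordinate on each of the two remaining arcs. Each arc contains a pole. We work on one of them, in the coordinates $(J,\tau)$. Since $d(L-J\Delta)=M\,d\tau-\Delta\,dJ$,
\begin{equation}\label{cross}
\partial_JM=-\partial_\tau\Delta.
\end{equation}

Where $\partial_J\Delta\ne0$, the level curves of $\Delta$ are graphs over $\tau$. If the level is in $2\pi\mathbb Q$, a fixed multiple of $L$ lies in the length spectrum. By Lemma \ref{sard}, $L$ is constant on the curve, so $M=0$ there. By density, $M=0$ wherever $\partial_J\Delta\neq0$.

Thus $\partial_J\Delta=0$ on the open set $\{M\ne0\}$, and \eqref{cross} gives $\partial_J^2M=0$ on that set. The same holds in the interior of $\{M=0\}$, hence everywhere. At $J=0$ the marked point is a pole, so the orbit is closed and both $\Delta$ and $L$ are constant in $\tau$. This gives $M=\partial_JM=0$ at $J=0$. Hence $M$ vanishes on both arcs, and on $\mathcal C$ by continuity.
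\end{proof}

We turn to the second deformation function. In any $\Omega\in\mathcal D$, a reflection changes $\mathbf J$ by $2\sin\phi\,\nu\times p$, and so it changes $J$ by $2\sin\phi\,Zh(\nu)$. Consequently
\begin{equation}\label{momentum}
\sum_j\sin\phi_j\,Zh(\nu_j)=0\qquad\text{along every periodic orbit.}
\end{equation}
The role of isospectrality is to provide many periodic orbits. The next proof combines the Birkhoff--Lewis reduction (see \cite{BK}) with an argument of Lusternik--Schnirelmann type. We write $\T=\R/\Z$.

\begin{proposition}\label{persist}
Let $(\Omega_\tau)_{0\le\tau\le1}$ be a continuous length-isospectral path with $\Omega_0\in\mathcal R$, and let $K$ exceed a suitable absolute constant. Let $(\theta,\omega)$ be coordinates on a part of the phase space, depending continuously on $\tau$, in which rotations act by translating $\theta_2$. Assume that, for $\theta\in\T^2$, $|\omega-\omega_*|\le1/K$ and all $\tau$:
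\begin{itemize}
\item[(i)] $Q\omega_*\in\Z^2$ for an integer $1\le Q\le K$;
\item[(ii)] $T_\tau$ is $K^{-10}$-close in $C^1$ to $(\theta,\omega)\mapsto(\theta+\omega,\omega)$;
\item[(iii)] $\|d\alpha_\tau\|_{C^1}\le K$, and the matrix $B=(d\alpha_\tau(\partial_{\omega_i},\partial_{\theta_j}))$ satisfies $\|B^{-1}\|\le K$.
\end{itemize}
Let $m\in\Z^2$ with $m_2\ne0$, and let $\beta\in\T$. Then there are $\theta$ with $m\cdot\theta=\beta$ and a $Q$-periodic orbit of $T_1$ whose $j$-th point is $K^{-7}$-close to $(\theta+j\omega_*,\omega_*)$ for $0\le j<Q$.
\end{proposition}

\begin{proof}
For $|\omega-\omega_*|\le1/(2K)$ and $j\le Q$, the map $T_\tau^j$ differs from $(\theta+j\omega,\omega)$ by $O(K^{-8})$ in $C^0$ and by $O(K^{-7})$ in $C^1$. By the contraction principle, there is a unique $g(\theta)$ in this disc such that the lift of $T^Q_\tau$ sends $(\theta,g(\theta))$ to a point $(\theta+Q\omega_*,\tilde g(\theta))$. Moreover,
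\[
g-\omega_*=O(K^{-8}/Q),\qquad \tilde g-g=O(K^{-8}),\qquad dg,\ d\tilde g=O(K^{-7}).
\]
Let $L(\theta)$ be the length of this orbit segment. Put $\iota_s(\theta)=(\theta,(1-s)g+s\tilde g)$ and
\[W_\tau=L-\int_0^1\alpha_\tau(\partial_s\iota_s)\,ds.
\]
By \eqref{exact}, $dL=\iota_1^*\alpha_\tau-\iota_0^*\alpha_\tau$. Cartan's formula then gives
\[
dW_\tau=\int_0^1 d\alpha_\tau(\partial_s\iota_s,d\iota_s(\cdot))\,ds=(\tilde g-g)^{\mathsf T}\big(B+O(K^{-6})\big).
\]
The last matrix is invertible. So the critical points of $W_\tau$ give periodic orbits, and its critical values lie in the length spectrum.

Let $c(\tau)$ be the infimum of $\max_\gamma W_\tau$ over the loops $\gamma$ homotopic to a circle $\theta_1=\mathrm{const}$. Both $c(\tau)$ and $\min W_\tau$ are critical values and are continuous in $\tau$, so they are constant by Lemma \ref{sard}. They coincide at $\tau=0$, because $W_0$ does not depend on $\theta_2$. Hence $c(1)=\min W_1$. Since $m_2\ne0$, every loop $\gamma$ meets the compact set $\{m\cdot\theta=\beta\}$. This set therefore contains a global minimum point of $W_1$, which gives the required orbit.
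\end{proof}

The frequency $\omega_*$ will be chosen as follows.

\begin{lemma}\label{arith}
Let $m\in\Z^2$ and $\omega\in\R^2$. Assume that $m\cdot\omega=1$, or that $m=(0,1)$ and $m\cdot\omega=0$. For each prime $P>|m|$ there are $Q\le|m|P$ and $\omega_*\in Q^{-1}\Z^2$ with $|\omega_*-\omega|\le|m|/P$ and the following property. For every Lipschitz function $F$ on $\T^2$, the mean of $F$ over $\{\theta+j\omega_*\}_{0\le j<Q}$ differs from its mean over $\{\theta':m\cdot\theta'=m\cdot\theta\}$ by at most $\mathrm{Lip}(F)|m|/P$.
\end{lemma}

\begin{proof}
Write $m=g m'$ with $m'$ primitive. Take a basis $e,e'$ of $\Z^2$ with $m'\cdot e=0$ and $m'\cdot e'=1$. Then $\omega=(m\cdot\omega)e'/g+se$ for some $s\in\R$. Define $\omega_*$ by replacing $s$ with a fraction $a/P$ such that $P\nmid a$ and $|s-a/P|\le1/P$. As $g$ and $P$ are coprime, $\omega_*$ generates a subgroup of order $Q=gP$. This subgroup has $P$ equally spaced points on each of the $g$ circles forming $\{m\cdot\theta=0\}$, and these circles have length $|e|\le|m|$.
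\end{proof}

\section{Preliminary results on spheroids and glancing orbits}\label{S4}

After a similarity, $E=\{\rho^2+z^2/(1+\varepsilon)\le1\}$ with $\varepsilon>-1$ and $\varepsilon\ne0$. In this section we write $\nu_z=\langle\nu,e_3\rangle$. Then
\[
h_E=\sqrt{1+\varepsilon\nu_z^2},\qquad p(\nu)=(\nu+\varepsilon\nu_ze_3)/h_E.
\]
The billiard in $E$ has the commuting integrals $J$ and $I=\sin\phi/h_E$, the latter being Joachimsthal's integral. For $0<I<1/\max h_E$, the level $J=0$ is a regular torus. It consists of the orbits in the oriented meridian planes which are tangent to a given confocal ellipse. Their rotation number ranges over $(0,1/2)$ and has positive derivative in $I$, by the twist property.

\begin{lemma}\label{spheroid}
Near each of these tori there are coordinates $(\theta,\omega)$ in which $T(\theta,\omega)=(\theta+\omega,\omega)$, rotations translate $\theta_2$, and the tori $\omega=\mathrm{const}$ are Lagrangian. On $J=0$ we have $\omega_2=0$, the angle $\theta_2$ labels the meridian plane, and $\theta_1$ is the angle variable of the planar billiard.
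\end{lemma}

\begin{proof}
Take Liouville--Arnold angles associated with the meridian cycle and the rotation cycle. The description on $J=0$ holds because the flow of $I$ preserves each meridian plane, by symmetry. To use the frequencies as coordinates, it remains to show that $\partial_J\omega_2\ne0$ at $J=0$.

The horizontal part of $\mathbf J$ does not vanish near the torus. Let $\chi$ be its argument, so that $2\pi\omega_2$ is the mean increment of $\chi$. At a reflection, $\mathbf J^+-\mathbf J^-=2I\varepsilon\nu_z\,\nu\times e_3$. From $\langle\mathbf J^\pm,p\rangle=0$ we get $\langle\mathbf J^\pm,\nu\rangle=-\varepsilon\nu_zJ$. Hence
\begin{equation}\label{precession}
\langle\mathbf J^-\times\mathbf J^+,e_3\rangle=2I\varepsilon(1+\varepsilon)\nu_z^2J.
\end{equation}
Thus the increment of $\chi$ is $\varepsilon I\nu_z^2J$ times a positive smooth function, and the claim follows.
\end{proof}

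We shall need the following planar result.

\begin{theorem}[Kaloshin--Sorrentino]\label{KS}
Consider an ellipse centered at the origin, with support function $h$. Let $\theta_1$ be the angle variable on the invariant curve of rotation number $1/q$. Suppose that a real continuous function $n$ of the normal satisfies, on this curve,
\[
\int_{\T} n(\nu)\sin\phi\;e^{-2\pi iq\theta_1}\,d\theta_1=0
\]
for every $q\ge3$. Then $n$ is an infinitesimal deformation through ellipses. That is, $n=n_1+n_2/h$, with $n_1$ a linear form and $n_2$ a quadratic form in $\nu$.
\end{theorem}

This is the basis property of \cite[Section 6]{KS}, written in terms of the support function. Indeed, $n\sin\phi$ is proportional to the perturbation in elliptic coordinates, and the integrals are its pairings with the dynamical modes $c_q,s_q$ of that paper. Together with five more functions these modes form a basis of $L^2$, so the space of solutions has dimension at most five. It contains the five-dimensional space of deformations through ellipses, since these preserve all rational caustics.

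Near the boundary, a version of Lazutkin's normal form \cite{Laz} replaces integrability.

\begin{lemma}\label{normal}
Fix $N\ge3$. There are $J_0,t_0>0$ such that every $\Omega\in\mathcal R$ near $E$ admits coordinates $(\theta,J,t)$, with $\theta\in\T^2$, $|J|\le2J_0$ and $|t|\le t_0$, which depend continuously on $\Omega$ in $C^\infty$ and have these properties.
\begin{itemize}
\item[$(a)$] Rotations translate $\theta_2$, and $\sin\phi=tw$ with $w$ smooth and positive. Moreover,
\[
G(\theta,J,t)=G(\theta,J,0)+O(t^2).
\]
\item[$(b)$] $T(\theta,J,t)=(\theta+\omega(J,t),J,t)+O(t^N)$, where $\omega=t\,(1,\Theta(J,t))$.
\item[$(c)$] On $t=0$, the field $D=\partial_{\theta_1}+\Theta(J,0)\partial_{\theta_2}$ is a positive multiple of $X$.
\item[$(d)$] $\partial_J\Theta\ne0$. The tori $(J,t)=\mathrm{const}$ are Lagrangian, and the Pfaffian of $d\alpha$ is comparable to $|t|$ in modulus.
\end{itemize}
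Here $O(t^k)$ denotes $t^k$ times a smooth function.
\end{lemma}

\begin{proof}
On $\phi=0$, consider the region where the Clairaut integral $J^0=J|_{\phi=0}$ is small. Its quotient by rotations is an annulus, fibered by the closed orbits $J^0=\mathrm{const}$ of the reduced geodesic flow. Let $\theta_1$ be the normalized time of $\kappa^{-2/3}X$ on these orbits, counted from the northward crossing of the equator. Let $\theta_2$ be $\chi/2\pi$ plus a function of $(\theta_1,J^0)$, chosen so that
\[
2\kappa^{-2/3}X=c(J^0)\big(\partial_{\theta_1}+\Theta_0(J^0)\partial_{\theta_2}\big).
\]
Take as further coordinates $J=J^0\cos\phi$ and $t=c(J^0)\kappa^{-1/3}\phi$. By Lemma \ref{glancing},
\begin{equation}\label{step}
\begin{aligned}
\theta'&=\theta+t(1,\Theta)+t^ka(\theta_1,J)+O(t^{k+1}),\\
t'&=t+t^{k+1}b(\theta_1,J)+O(t^{k+2}),
\end{aligned}
\end{equation}
with $k=2$ and $\Theta=\Theta_0(J)$. The reversibility in Lemma \ref{glancing} forces $a=b=0$, so \eqref{step} holds with $k=3$.

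Suppose that \eqref{step} holds for some $k\ge3$, and denote means in $\theta_1$ by a bar. Replace $t$ by $t-t^kb_1$, where $\partial_{\theta_1}b_1=b-\bar b$. This turns $b$ into $\bar b$ and $a$ into $a+b_1(1,\Theta_0)$. Necessarily $\bar b=0$. Otherwise the reduced map on a level of $J$, or its inverse, would send a thin annulus $\{0<t<t_1\}$ onto a set of smaller area. Choose the mean of $b_1$ so that the new $a$ has $\bar a_1=0$. Then replace $\theta$ by $\theta-t^{k-1}A$, where $\partial_{\theta_1}A=a-\bar a$, and add $t^{k-1}\bar a_2$ to $\Theta$. We obtain \eqref{step} with $k+1$. All these changes are $O(t^2)$, which proves $(a)$--$(c)$.

The number $2\pi\Theta_0$ is the mean of $D\chi$. For $E$, dividing \eqref{precession} by $I$ and letting $I\to0$ shows that $D\chi$ is $\varepsilon\nu_z^2J$ times a positive function. So $\Theta_0'(0)\ne0$, and the first claim of $(d)$ follows by continuity. The tori are Lagrangian because $\partial_{\theta_2}$ is a constant multiple of the Hamiltonian field of $J$. The last claim follows from the expression of $d\alpha\wedge d\alpha$.
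\end{proof}

\section{Proof of Theorem \ref{TA}}\label{S5}

Regard $n=\partial_\tau h_\tau$ as a function of the height $z$ on $\partial\Omega_\tau$. We first study it at the equator. There we write the boundary as
\[
\tfrac12\rho^2+V(z,\tau)=0,\qquad V\sim\sum_{i\ge0}V_i(\tau)z^i,\qquad V_1=0,\qquad \mu:=2V_2>0.
\]
Dots and primes denote derivatives in $\tau$ and $z$. The law of reflection reads $u_{j-1}-u_j=\lambda_j(x_j,y_j,V'(z_j))$ with $\lambda_j>0$. If $l_j=|p_{j+1}-p_j|$, its vertical component and \eqref{M} become
\begin{gather}
\frac{z_{j+1}-z_j}{l_j}-\frac{z_j-z_{j-1}}{l_{j-1}}=-\lambda_jV'(z_j),\label{vertical}\\
\sum_{j=0}^{q-1}\lambda_j\dot V(z_j)=0.\label{MV}
\end{gather}

Fix a large odd $q=2k+1$ and let $z=z_0$ tend to $0$. At $z=0$, the numbers $l_j=l$ and $\lambda_j=\lambda$ do not depend on $j$. Linearizing \eqref{vertical} and using $z_{-1}=z_1$, we get
\begin{equation}\label{cos}
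z_j=z\cos j\vartheta+O(z^2),\qquad 2-2\cos\vartheta=l\lambda\mu.
\end{equation}
The condition $z_k=z_{k+1}$ gives $q\vartheta\in2\pi\Z$. Since $p_0\dots p_k$ approximates half an oscillation, $\vartheta=2\pi/q$.

\begin{lemma}\label{jets}
For every $\tau$, the function $n$ vanishes to infinite order at $z=0$.
\end{lemma}

\begin{proof}
Otherwise, let $a$ be the least index for which $V_a$ is not constant on $[-1,1]$. By \eqref{MV} and \eqref{cos}, $\dot V_a\sum_j\cos^aj\vartheta=0$. So $a$ is odd, and $a\ge3$ by the normalization. Let $b$ be the least odd index with $V_b\not\equiv0$. Then $3\le b\le a$, and we can fix $\tau$ with $V_b\dot V_a\ne0$. Take $q>a+b$.

We compare with the surface defined near the equator by the even part of $V$. It has the same linearization, so it has its own orbits as in Lemma \ref{symmetric}, for small $z$. We mark them with a superscript $e$. By symmetry, $z_j^e$ is odd in $z$ and $\lambda_j^e$ is even.

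First start the orbit in $\Omega_\tau$ at height $z$ with the angle $\phi^e(z)$. In the slab visited by the two orbits, the surfaces are $O(z^{b-1})$-close in $C^1$. So the quantities $z_j,l_j,\lambda_j$ of the two orbits differ by $O(z^{b-1})$. Subtracting the two equations \eqref{vertical} gives
\begin{equation}\label{compare}
z_j=z_j^e+V_bz^{b-1}w_j+O(z^b),\qquad \lambda_j=\lambda_j^e+O(z^{b-1}),
\end{equation}
where
\[
w_{j+1}-2w_j\cos\vartheta+w_{j-1}=-b\,l\lambda\cos^{b-1}j\vartheta,\qquad w_0=0,\quad w_{-1}=w_1.
\]
Write $\cos^{b-1}s=\sum_ic_i\cos is$, where $i=0,2,\dots,b-1$ and $c_i>0$. Then
\[
w_j=\frac{b(1-\cos\vartheta)}{\mu}\sum_ic_i\,\frac{\cos ij\vartheta-\cos j\vartheta}{\cos\vartheta-\cos i\vartheta}.
\]
In particular $w_k=w_{k+1}$, so $\langle u_k,e_3\rangle/z=O(z^{b-1})$. Hence the angle given by Lemma \ref{symmetric} differs from $\phi^e(z)$ by $O(z^{b-1})$. Since $\partial_\phi z_j=O(z)$, the orbit of that lemma satisfies \eqref{compare} as well.

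Insert \eqref{compare} in \eqref{MV} and take the even part in $z$. If $U$ is the even part of $\dot V$, we get
\[
\sum_j\lambda_j^eU(z_j^e)+a\lambda V_b\dot V_a\,z^{a+b-2}\sum_jw_j\cos^{a-1}j\vartheta=O(z^{a+b-1}).
\]
Sums of even powers of $\cos j\vartheta$ are positive. Therefore $U=O(z^{a+b-2})$, and
\[
\dot V_{a+b-2}\sum_j\cos^{a+b-2}j\vartheta+aV_b\dot V_a\sum_jw_j\cos^{a-1}j\vartheta=0.
\]
Divide by $q$. As $q>a+b$, the discrete means of these trigonometric polynomials equal their integral means. Let $c_i'>0$ be the mean of $\cos^{a-1}s\cos is$, and note that $\cos^as$ has mean zero. It follows that
\[
\sum_ic_ic_i'\,\frac{1-\cos\vartheta}{\cos\vartheta-\cos i\vartheta}
\]
takes the same value at $\vartheta=2\pi/q$ for all large odd $q$. It is a rational function of $\cos\vartheta$, so it is constant. But at $\vartheta=2\pi/b$ the term $i=b-1$ has a pole and the other terms do not. This is a contradiction.
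\end{proof}

From now on $\tau$ is fixed. The next step is the weighted contraction of \cite{BBN}, with powers of $z$ in place of powers of the frequency.

\begin{lemma}\label{contraction}
The function $n$ vanishes near the equator.
\end{lemma}

\begin{proof}
Fix a large odd $q$ and $\varrho\in(\cos(\pi/q),1)$. By \eqref{cos}, there is $\delta_0>0$ such that $|z_j|\le\varrho|z|$ and $\sin\phi_j\le2\sin\phi_0$ whenever $|z|\le\delta_0$ and $1\le j\le q-1$. By Lemma \ref{jets}, the norm
\[
\|n\|_s=\sup_{0<|z|\le\delta_0}|n(z)|\,|z|^{-s}
\]
is finite for every $s>0$. Solving \eqref{M} for the term $j=0$ gives $\|n\|_s\le2q\varrho^s\|n\|_s$. For large $s$, this forces $\|n\|_s=0$.
\end{proof}

We can now conclude. Let $\rho_0$ be the infimum of the numbers $\rho_1>0$ such that $n=0$ on $\partial\Omega_\tau\cap\{\rho\ge\rho_1\}$. By Lemma \ref{contraction}, $\rho_0$ is smaller than the equatorial radius. Suppose $\rho_0>0$. Take $p_0\in\mathcal C$ on either parallel of radius $\rho_0$, say with $z_0>0$. We claim that, for large odd $q$,
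\begin{equation}\label{inside}
\rho(p_j)>\rho_0\qquad(1\le j\le q-1).
\end{equation}

The limiting half oscillation crosses the equator once, transversally. Hence $z_0,\dots,z_k$ changes sign once. Since $\langle u_j-u_{j-1},e_3\rangle$ has the sign of $-z_j$, the sequence $\langle u_j,e_3\rangle$ starts negative, decreases, and then increases to $0$ at $j=k$. Thus $z_0>z_1>\dots>z_k$. The radius is a strictly concave function of the height, and $z_{q-j}=z_j$. So it suffices to prove \eqref{inside} for $j=k$.

The midpoint of the horizontal chord is at distance $|J|=\rho_0\cos\phi_0$ from the axis. Therefore
\[
\rho(p_k)^2-\rho_0^2=l_k^2/4-\rho_0^2\sin^2\phi_0.
\]
By Clairaut's relation, $p_k$ tends to the other parallel of radius $\rho_0$. Let $\kappa_0$ and $\kappa_1$ be the normal curvatures of the initial and final parallels. By Lemmas \ref{glancing} and \ref{symmetric},
\[
\phi_0=\sigma_q\kappa_0^{1/3}/q,\qquad l_k/2\sim\sigma_q\kappa_1^{-2/3}/q.
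\]
Neither parallel is the equator, so $\kappa_0,\kappa_1<1/\rho_0$ by Meusnier's theorem. Hence $\kappa_1^{-2/3}>\rho_0^{2/3}>\rho_0\kappa_0^{1/3}$, which proves \eqref{inside}.

For a fixed such $q$, \eqref{inside} persists when $p_0$ moves slightly, and \eqref{M} then reduces to $n(z_0)=0$. So $n$ vanishes near both parallels of radius $\rho_0$, contradicting the definition of $\rho_0$. Thus $\rho_0=0$ and $n\equiv0$. \qed

\section{Proof of Theorem \ref{TB}}\label{S6}

Suppose that the theorem fails. Then there is a sequence of continuous, aligned, length-isospectral paths $(h^i_\tau)_{0\le\tau\le1}$ which start in $\mathcal R$, do not stay in $\mathcal R$, and converge to $h_E$ in $C^\infty$ uniformly in $\tau$. After shortening and reparametrizing each path, we may assume that
\[
n_i:=Zh^i_1\quad\text{satisfies}\quad 0<\eta_i:=\|n_i\|_{H^6(S^2)}=\max_\tau\|Zh^i_\tau\|_{H^6(S^2)}.
\]
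Each $n_i$ has mean zero on the parallels. By alignment, $n_i$ and $\nabla n_i$ vanish at $\pm e_3$. These conditions make up for the missing periods $q<3$, as the normalization at the marked and auxiliary points does in \cite{BBN}.

\begin{lemma}\label{limit}
If a subsequence of $n_i/\eta_i$ converges in $C^1$, its limit $n$ is zero.
\end{lemma}

\begin{proof}
Fix $q\ge3$ and use the coordinates of Lemma \ref{spheroid} near $\omega=(1/q,0)$. Let $m=(q,m_2)$ with $m_2\ne0$, or let $m=(0,1)$. For a large prime $P$, choose $\omega_*$ by Lemma \ref{arith}. For every large $K$, the hypotheses of Proposition \ref{persist} hold once $i$ is large enough.

Apply \eqref{momentum} to the resulting orbits, divide by $\eta_i$, and let first $i$ and then $K$ tend to infinity. For each $\beta$ we obtain $\theta$ with $m\cdot\theta=\beta$ such that $F=n\sin\phi$ has sum zero on the orbit $(\theta+j\omega_*,\omega_*)$. Now let $P\to\infty$. By Lemma \ref{arith}, on the torus $\omega=(1/q,0)$ the function $F$ has mean zero on every level set of $m\cdot\theta$.

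In particular, $\widehat F(q,m_2)=0$ for $m_2\ne0$. This also holds for $m_2=0$, since $n$ has mean zero on the parallels. So Theorem \ref{KS} applies to the restriction of $n$ to each great circle through $\pm e_3$. The conditions at the poles reduce this restriction to
\[
c\,\big(1-\langle\nu,e_3\rangle^2\big)/h_E,
\]
where $c$ depends on the circle. The choice $m=(0,1)$ shows that $F$ has mean zero in each meridian plane. Hence $c=0$.
\end{proof}

It remains to show that $n_i/\eta_i$ cannot escape to high frequencies.

\begin{lemma}\label{compact}
There is $C>0$ such that $\|n_i\|_{H^6}\le C\|n_i\|_{H^{11/2}}$ for all large $i$.
\end{lemma}

\begin{proof}
We drop the index $i$; all constants are independent of it. Let $\bar h_\tau$ be the average of $h_\tau$ over rotations. We have $\|h_\tau-\bar h_\tau\|_{L^2}\le\eta$, and all derivatives are bounded. By interpolation,
\begin{equation}\label{interp}
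\|h_\tau-\bar h_\tau\|_{C^r}\le C_r\eta^{1/2}\qquad\text{for every }r.
\end{equation}
For each $\tau$ we use the coordinates of Lemma \ref{normal} for $\bar h_\tau$, with an absolute $N$ fixed below. In those for $\tau=1$, put
\[
\Phi(\theta,J,t)=w\,n(\nu),\qquad F=\Phi|_{t=0},\qquad f=n(\nu)|_{t=0}.
\]
Hats denote Fourier coefficients in $\theta$. Those with $m_2=0$ vanish.

Fix a small $\gamma>0$. For $|J|\le J_0$, call $m\in\Z^2$ \emph{admissible} if
\[
m_2\ne0,\qquad m_1+m_2\Theta(J,0)\ge\gamma|m|,\qquad \Lambda_0\le|m|\le\eta^{-1/(2N)},
\]
where $\Lambda_0$ is large in terms of $\gamma$. In $(a)$ and $(b)$, constants may depend on $\gamma$.

\medskip
$(a)$ \emph{One equation for each admissible frequency.} Put $\Lambda=|m|$. By the intermediate value theorem there is $t_m\asymp1/\Lambda$ such that $\omega=\omega(J,t_m)$ satisfies $m\cdot\omega=1$. We claim that
\begin{equation}\label{coefficient}
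|\widehat\Phi(m,J,t_m)|\le C\Lambda^{-8}\|n\|_{C^1}.
\end{equation}
Apply Lemma \ref{arith} with a prime $P\in[\Lambda^{11},3\Lambda^{11}]$. Then $Q\le3\Lambda^{12}$ and $|\omega_*-\omega|\le\Lambda^{-10}$.

By Lemma \ref{normal}$(d)$, and because all the $\bar h_\tau$ are close to $h_E$, the frequencies can replace $(J,t)$ as coordinates on a disc of radius $ct_m$ about $\omega$, for every $\tau$. The derivatives of order $k$ of $(J,t)$ with respect to $\omega$ are $O(\Lambda^k)$. Lemmas \ref{glancing} and \ref{normal}, together with \eqref{interp}, therefore provide an exponent $C_0\ge13$, independent of $N$ and $\gamma$, with two properties:
\begin{itemize}
\item for the form associated with $\bar h_\tau$, both norms in Proposition \ref{persist}(iii) are $O(\Lambda^{C_0-1})$;
\item the error in (ii), and the change in $d\alpha$ when $\bar h_\tau$ is replaced by $h_\tau$, are $O(\Lambda^{C_0}(\Lambda^{-N}+\eta^{1/2}))$ in $C^1$.
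\end{itemize}
Fix $N=12C_0$. Since $\eta^{1/2}\le\Lambda^{-N}$, Proposition \ref{persist} applies with $K=\Lambda^{C_0}$.

For each $\beta$ we thus get a periodic orbit in $\Omega_1$ which, in the coordinates $(\theta,J,t)$, is $O(\Lambda^{-9})$-close to $(\theta+j\omega_*,J,t_m)$, with $m\cdot\theta=\beta$. By \eqref{momentum}, the function $t\Phi=n\sin\phi$ has sum zero on it. By Lemma \ref{arith}, the mean of $t_m\Phi(\cdot,J,t_m)$ on $\{m\cdot\theta=\beta\}$ is $O(\Lambda^{-9}\|n\|_{C^1})$. Integrating against $e^{-2\pi i\beta}$ gives \eqref{coefficient}.

\medskip
$(b)$ \emph{Passing to $t=0$.} By Lemma \ref{normal}$(a)$ and Taylor's formula,
\[
\Phi=F+\sum_{|a|\le3}t^{e_a}c_a(\theta,J,t)\,\partial^af+O\big(t^8\|n\|_{C^4}\big),\qquad e_a=\max(1,2|a|).
\]
Here $\partial^a$ is a derivative in $(\theta,J)$, and the $c_a$ are bounded with all their derivatives. With \eqref{coefficient}, this gives, for admissible $m$,
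\[
|m|^6|\widehat F(m,J)|\le C\sum_{|a|\le3}|m|^{6-e_a}\sum_{m'\in\Z^2}\frac{|\widehat{\partial^af}(m',J)|}{(1+|m-m'|)^{9}}+\frac{C\|n\|_{C^4}}{|m|^2}.
\]
Note that $0\le6-e_a\le5$ and $6-e_a+|a|\le5$. We use $|m|\le(1+|m'|)(1+|m-m'|)$, apply Young's inequality and integrate in $J$. Since $f$ is the pull-back of $n$ by a submersion and $H^{11/2}(S^2)\subset C^4$, we obtain
\begin{equation}\label{cone}
\int_{-J_0}^{J_0}\ \sum_{m\ \mathrm{admissible}}|m|^{12}|\widehat F(m,J)|^2\,dJ\le C\|n\|^2_{H^{11/2}}.
\end{equation}

\medskip
$(c)$ \emph{Recovering all derivatives.} We estimate $D^6F$ in $L^2(\T^2\times[-J_0,J_0])$ by Parseval's identity. There are four kinds of frequencies.
\begin{itemize}
\item Admissible frequencies and their opposites are controlled by \eqref{cone}.
\item Those with $|m_1+m_2\Theta(J,0)|<\gamma|m|$ contribute at most $C_1\gamma^6\|n\|_{H^6}$, with $C_1$ independent of $\gamma$.
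\item Those with $|m|<\Lambda_0$ contribute at most $C_\gamma\|n\|_{L^2}$.
\item Those with $|m|>\eta^{-1/(2N)}$ contribute at most $C\eta^2$, because $n$ is bounded in $H^{6+4N}$.
\end{itemize}
Hence
\[
\|D^6F\|_{L^2}\le C_1\gamma^6\|n\|_{H^6}+C_\gamma\|n\|_{H^{11/2}}+C\eta^2.
\]

On the other hand, regard $n$ as a function on the boundary of the body $\bar h_1$. By Lemma \ref{normal}$(c)$, $D^6F$ is a positive multiple of $\nabla^6n(v,\dots,v)$, up to terms of lower order. Above every point, including the poles, the region $|J|\le J_0$ contains an arc of directions $v$ whose length is bounded below. A homogeneous polynomial of degree six is controlled by its $L^2$ norm on such an arc, and $\nabla^6n$ is symmetric up to terms of lower order. Therefore
\[
\|D^6F\|_{L^2}\ge c_1\|n\|_{H^6}-C\|n\|_{H^5},
\]
with $c_1>0$ independent of $\gamma$. Choose $\gamma$ so that $C_1\gamma^6\le c_1/2$. Since $\eta=\|n\|_{H^6}$ tends to zero, the term $C\eta^2$ can be absorbed, and the lemma follows.
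\end{proof}

The functions $n_i/\eta_i$ have norm one in $H^6$. So a subsequence converges in $H^{11/2}$, and hence in $C^1$. Its limit is nonzero by Lemma \ref{compact} and zero by Lemma \ref{limit}. This contradiction proves Theorem \ref{TB}, and with it Theorem B. \qed

\end{document}
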